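\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Sha}{\mathrm{III}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ov}{\overline}

\begin{document}

\begin{center}
{\bf\Large Zero-cycles on diagonal quartic surfaces\\
and the $2$-primary Brauer group}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
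\end{center}

\begin{abstract}
\noindent Transcendental Brauer classes are known to obstruct weak approximation on the Fermat quartic surface. Assuming that Tate--Shafarevich groups of elliptic curves are finite, we prove that for zero-cycles modulo powers of $2$ there is no other obstruction, over every number field containing the eighth roots of unity. Over these fields all non-constant Brauer classes are transcendental, and their orders become arbitrarily large as the field grows. We deduce this from a general theorem on non-isotrivial elliptic surfaces with rational $2$-torsion and rational singular fibres.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective surface over a number field $k$, with a rational point $o$. Write $A_0(X)$ for the Chow group of zero-cycles of degree zero, and $X_v$ for the surface over the completion $k_v$. By global reciprocity, the image of $A_0(X)$ is orthogonal to $\Br(X)$ under the pairing
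\[
\prod_v A_0(X_v)\times\Br(X)\to\Q/\Z,\qquad ((z_v),\alpha)\mapsto\sum_v\inv_v\,\alpha(z_v).
\]
Colliot-Th\'el\`ene, Sansuc, Kato and Saito conjectured that this is the only constraint on global cycles (see \cite{CT}, \cite[Chapter 15]{CTS}). We are concerned with the following $2$-primary form of their conjecture.

\begin{itemize}
\item[(E$_2$)] Suppose that $(z_v)\in\prod_vA_0(X_v)$ is orthogonal to the $2$-primary subgroup $\Br(X)\{2\}$. Then for every finite set of places $\Sigma$ and every $m\geq1$ there is $z\in A_0(X)$ with $z-z_v\in2^mA_0(X_v)$ for all $v\in\Sigma$.
\end{itemize}

Consider the surface $S:x^4-y^4=z^4-w^4$. Ieronymou \cite{I} wrote down the $2$-torsion of its geometric Brauer group. He then showed that one of these classes, $\mathcal B$, obstructs weak approximation over $\Q(i,\sqrt[4]2)$, although the algebraic Brauer group is constant there. So transcendental classes do impose conditions on $S$. It is natural to ask whether they impose all the conditions. Our answer is the following.

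\begin{theorem}\label{quartic}
Assume that $\Sha(E)\{2\}$ is finite for all elliptic curves $E$ over number fields. Let $X/k$ be a smooth diagonal quartic surface whose $48$ lines are defined over $k$. Then $X$ satisfies {\rm(E$_2$)}. In particular $S$ satisfies {\rm(E$_2$)} over every number field containing $\Q(i,\sqrt2)$.
\end{theorem}

For example, let $k$ contain $\Q(i,\sqrt[4]2)$. Then the invariants of $\mathcal B$ on a global zero-cycle can be prescribed at the places above $2$, provided that their sum is zero (corollary \ref{cor}). Theorem \ref{quartic} is a case of a result that puts no bound on the geometric genus.

\begin{theorem}\label{main}
Make the same assumption on $\Sha$. Let $\pi:X\to\PP^1_k$ be an elliptic surface with a section. Suppose that the generic fibre has non-constant $j$-invariant and all its $2$-torsion rational, and that every singular fibre lies over a $k$-point. Suppose also:
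\begin{itemize}
\item[{\rm(N)}] no non-zero $\alpha\in\Br(X)[2]$ with $\alpha(o)=0$ vanishes on $A_0(X_v)$ for all $v$.
\end{itemize}
Then $X$ satisfies {\rm(E$_2$)}.
\end{theorem}

These theorems fall short of the full conjectures in three ways. They are conditional on the finiteness of $\Sha$, as is Saito's theorem for curves \cite{Sa}. They do not treat odd primes. Finally, they concern zero-cycles, so they do not settle Skorobogatov's conjecture on rational points of $K3$ surfaces.

Let us recall what was known. The conjecture on zero-cycles has been proved for many fibrations into rationally connected varieties, see Harpaz and Wittenberg \cite{HW}. These varieties have no holomorphic $2$-forms. For $K3$ surfaces, Ieronymou \cite{I2} deduced the statement on zero-cycles from Skorobogatov's conjecture, and Gazaki and Love \cite{GL} gave evidence at odd primes for Kummer surfaces. The descent-fibration method of Swinnerton-Dyer gives the Hasse principle for certain elliptic, diagonal quartic and Kummer surfaces \cite{CSS,SD,SSD,Hz,CTS26}. It also gives zero-cycles of degree one on some surfaces of general type \cite{CScS}. In those results only algebraic classes play a role. As far as we know, (E$_2$) had not been proved, even assuming finiteness of $\Sha$, in a situation where transcendental classes of unbounded order obstruct.

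We also use the descent-fibration method. Schinzel's hypothesis is replaced by Kai's theorem on linear forms in primes, as in the work of Koymans and Pagano \cite{KP}; compare \cite{CTS26} over $\Q$. We lower a Selmer group one prime at a time, following Swinnerton-Dyer and Mazur--Rubin \cite{MR}. We turn local cycles into local points over an extension of $k$, as Liang does \cite{L}.

A $2$-descent controls a point only modulo doubles, so it seems unable to see a class of order $2^m$. The main new point is that it can. We study reciprocity laws $\chi$ satisfied by global cycles. By induction $2\chi$ is a Brauer class $\beta$. Away from the singular fibres $\beta$ is then twice a possibly ramified class $\gamma$, and $\chi-\gamma$ is within reach of a $2$-descent.

Section 2 collects the results we quote. In section 3 we construct $\gamma$. Section 4 contains the descent, and section 5 the proof of theorem \ref{main}. In section 6 we verify its hypotheses for diagonal quartic surfaces.

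\section{Notation and preliminaries}

Cohomology is \'etale and all fields have characteristic zero. We write $K^*/2$ for $K^*/K^{*2}$ and $(a,b)$ for the class of a quaternion algebra. Over a local field we identify Brauer classes with their invariants in $\Q/\Z$. If $T$ is a finite set of places of $k$ containing the archimedean ones, $\cO_T$ is the ring of $T$-integers. If $a$ has even valuation at an odd prime $\fp$, we put $[a/\fp]=0$ when $a$ is a square in $k_\fp$, and $[a/\fp]=\frac12$ otherwise.

Let $E/K$ be the elliptic curve
\[
y^2=(x-c_1)(x-c_2)(x-c_3).
\]
Put $R_j=(c_j,0)$ and $M=E[2]$. We identify $H^1(K,M)=K^*/2\otimes M$ with the group of triples $(a_1,a_2,a_3)$ in $K^*/2$ with product $1$. Here $s\otimes R_j$ has $j$-th coordinate $1$ and the other two coordinates $s$. The Kummer map $\delta=(\delta_1,\delta_2,\delta_3):E(K)\to H^1(K,M)$ has kernel $2E(K)$, and $\delta_j(x,y)=x-c_j$ when $x\neq c_j$.

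For $K$ local we put $W=\delta(E(K))$. This subgroup is isotropic for the pairing
\begin{equation}\label{pairing}
\langle a,b\rangle=(a_1,b_2)+(a_2,b_1),\qquad\text{which satisfies}\quad \langle s\otimes R_j,b\rangle=(s,b_j).
\end{equation}
For $K$ a number field, $\Sel(E)\subset H^1(K,M)$ is the $2$-Selmer group. By Cassels, if $\Sha(E)\{2\}$ is finite then $\Sha(E)[2]$ has even dimension over $\mathbb F_2$.

\begin{lemma}\label{local}
Let $K$ be a non-archimedean local field of odd residue characteristic, with valuation $v$ and uniformiser $\varpi$. Number the $c_j$ so that $v(c_1-c_2)\geq v(c_1-c_3)=v(c_2-c_3)=r$.
\begin{enumerate}
\item If $v(c_1-c_2)>r$ and $c_1-c_3$ is a square, then $W=K^*/2\otimes R_3$.
\item If $v(c_1-c_2)=r$ and $r$ is even, then $W=\cO_K^*/2\otimes M$.
\item If $r$ is odd and every $c_j-c_l$ with $j\ne l$ is a square times a power of $\varpi$, then $W=\varpi\otimes M$.
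\end{enumerate}
\end{lemma}

\begin{proof}
The group $W$ has order $4$. In case 1, take a point with $y\neq0$; such points are dense. If $v(x-c_1)>r$ then $x-c_3$ is a square. Otherwise $(x-c_1)(x-c_2)$ is a square, and again $x-c_3$ is a square. Hence $\delta_3$ is trivial. In case 2 the curve has good reduction. In case 3 both $\delta(R_3)=(\varpi,\varpi,1)$ and $\delta(R_1)$ lie in $\varpi\otimes M$. They are independent because $\delta_3(R_1)=\varpi$.
\end{proof}

We use the following three results.

\begin{lemma}[{\cite[Lemme 1.8]{W}}]\label{cont}
If $X$ is smooth and projective over a local field $K$, then the map $X(K)\to CH_0(X)/n$ is locally constant for every $n\geq1$.
\end{lemma}

\begin{theorem}[{Harari \cite[Th\'eor\`eme 2.1.1]{Ha}}]\label{harari}
Let $V$ be a dense open subset of a smooth, projective, geometrically integral variety $Y$ over a number field $k$. If $\alpha\in\Br(V)$ vanishes on $V(k_v)$ for almost all $v$, then $\alpha\in\Br(Y)$.
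\end{theorem}

\begin{theorem}[{Kai \cite[\S13]{K}}]\label{kai}
Let $f_1,\dots,f_r$ be pairwise non-proportional linear forms in two variables over a number field $k$. Let $T$ be a finite set of places containing the archimedean ones and those whose residue field has at most $r$ elements. Suppose that each $f_i$ has coefficients in $\cO_T$, one of them a unit. For each non-complex $v\in T$ let $\Omega_v\subset k_v^2$ be a non-empty open set, stable under positive scalars if $v$ is real. Then there is $\mathbf x\in\cO_T^2$, lying in every $\Omega_v$, such that the ideals $f_i(\mathbf x)\cO_T$ are distinct non-zero primes.
\end{theorem}

This is the extension to number fields of a consequence of the theorem of Green, Tao and Ziegler.

\section{Halving a Brauer class}

In sections 3 to 5, $X$ is as in theorem \ref{main}. Both $A_0$ and $\Br$ are birational invariants, so we take $X$ relatively minimal. Choose the coordinate $t$ on $\PP^1$ so that the fibres at $0$ and $\infty$ are smooth. Let $e_1,\dots,e_n\in k^*$ be the points with singular fibre, and put
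\[
U=\mathbb A^1\setminus\{e_1,\dots,e_n\},\qquad\tau_i=1-t/e_i,\qquad\cE=\pi^{-1}(U).
\]
A minimal Weierstrass equation has $c_j\in k[t]$, and each $c_j-c_l$ is a constant times a monomial in the $\tau_i$. We write $E_t$ for the fibre at $t$, and $W(t)$ for its Kummer image when $t$ is a point over a local field. Condition (N) does not depend on $o$, and we take $o$ to be the origin of $E_0$.

Let $\Br'(\cE)$ be the group of classes that vanish on the zero section. The Leray spectral sequence identifies it with $H^1(U,\cE)$. Let $K$ be a local field and $t\in U(K)$. A class in $\Br'(\cE)$ defines a character of $E_t(K)$ by evaluation. Up to a universal sign, this is the character that Tate duality attaches to its specialisation in $H^1(K,E_t)$.

\begin{lemma}\label{half}
Let $\beta\in\Br'(\cE)$. Suppose that for every place $v$ and every $t\in U(k_v)$, the character of $E_t(k_v)$ defined by $\beta$ is twice a continuous character of finite order. Then $\beta=2\gamma$ for some $\gamma\in\Br'(\cE)$.
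\end{lemma}

\begin{proof}
We have the exact sequence
\[
H^1(U,\cE)\xrightarrow{\,2\,}H^1(U,\cE)\xrightarrow{\,\partial\,}H^2(U,M),
\]
and $H^2(U,M)\cong(\Br(U)[2])^2$ because $\Pic(U)=0$. By Tate duality the specialisation of $\beta$ at any $t\in U(k_v)$ lies in $2H^1(k_v,E_t)$. Hence both components of $\partial\beta$ vanish on every $U(k_v)$. By theorem \ref{harari} they lie in $\Br(\PP^1)=\Br(k)$. Being everywhere locally trivial, they are zero.
\end{proof}

We know nothing about the residues of $\gamma$. The next lemma provides local fibres with bad reduction on which they do not matter.

\begin{definition}
Let $\gamma\in\Br'(\cE)$, and let $K\supset k$ be a non-archimedean local field of odd residue characteristic. A point $t\in U(K)$ is \emph{special of type} $j\in\{1,2,3\}$ if all the $\tau_i(t)$ are squares, $\gamma$ vanishes on $E_t(K)$, and $W(t)=K^*/2\otimes R_j$.
\end{definition}

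\begin{lemma}\label{special}
For each $\gamma\in\Br'(\cE)$ there is a finite Galois extension $N/k$ with the following properties.
\begin{enumerate}
\item The non-zero numbers $-1$, $e_i$, $e_i-e_l$ and $(c_j-c_l)(0)$ are squares in $N$.
\item If $K$ as above contains $N$, then $U(K)$ has special points of all three types.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth connected curve $C/\ov k$, finite over $\PP^1$, such that the $\tau_i$ are squares in $\ov k(C)$ and the torsor $\gamma\in H^1(U,\cE)$ has a $\ov k(C)$-point. The function $(c_1-c_2)/(c_1-c_3)$ is non-constant, since the $j$-invariant is. Let $w_3\in C$ be one of its zeros, and choose $w_1,w_2$ similarly. Take $N$ satisfying part 1 over which all these data are defined.

If $K\supset N$, there are $K$-points of $C$ different from $w_3$ and arbitrarily close to it. Let $t$ be the image of such a point. Then $t\in U(K)$, the $\tau_i(t)$ are squares, and $\gamma$ specialises to zero. Moreover $(c_1-c_3)(t)$ is a square and has smaller valuation than $(c_1-c_2)(t)$. By lemma \ref{local}, $t$ is special of type $3$. The other types are symmetric.
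\end{proof}

\section{A fibre with small Selmer group}

Fix $\gamma\in\Br'(\cE)$ such that $2\gamma\in\Br(X)$, and a field $N$ as in lemma \ref{special}. Put
\[
\Delta_0=\ker(k^*/2\to N^*/2),\qquad
\mathcal H=(\Delta_0\times\langle\tau_1,\dots,\tau_n\rangle)\otimes M\subset H^1(U,M).
\]
Both groups are finite. Fix a finite set of places $\Sigma_0$ containing the archimedean places, those above $2$, those ramified in $N$, and those whose residue field has at most $2n+1$ elements. We enlarge $\Sigma_0$ so that the numbers in part 1 of lemma \ref{special} are units and the $c_j$ are integral outside it. We also require that $\gamma$ extend to the evident model of $\cE$ over $\cO_{\Sigma_0}$, and that $2\gamma$ extend to a proper model of $X$. In particular
\begin{equation}\label{doubles}
\gamma\ \text{vanishes on}\ 2E_t(k_v)\qquad\text{for } v\notin\Sigma_0,\ t\in U(k_v).
\end{equation}

Let $V=\cE\times\mathbb G_m$, with coordinate $\mu$ on the second factor. Put $\lambda=t\mu$ and
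\[
l_0=\mu,\qquad l_i=\mu\tau_i=\mu-\lambda/e_i\quad(1\leq i\leq n).
\]
Let $\mathcal F\subset H^1(V,\Z/2)$ be the finite group generated by $\Delta_0$, the $l_i$, and the coordinates $\delta_1,\delta_2$ of the torsor $[2]:\cE\to\cE$.

\begin{definition}
Let $T\supset\Sigma_0$ be a finite set of places. For $v\in T$ let $y_v=(P_v,\mu_v)\in V(k_v)$ and put $t_v=\pi(P_v)$. The family $(y_v)_{v\in T}$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $\sum_{v\in T}(f(y_v),g(y_v))=0$ for all $f,g\in\mathcal F$;
\item[(A2)] for each $j$ there is $v\in T$, split completely in $N$, such that $t_v$ is special of type $j$ and $\delta(P_v)$ is non-trivial;
\item[(A3)] for each $b\in\mathcal H$ outside $\delta(\cE(U))$ there is $v\in T$ with $b(t_v)\notin W(t_v)$.
\end{itemize}
\end{definition}

This section is devoted to the following theorem.

\begin{theorem}\label{point}
Assume that $\Sha(E_t)\{2\}$ is finite for all $t\in U(k)$. Let $(y_v)_{v\in T}$ be admissible. Then there is $P\in\cE(k)$ such that
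\begin{enumerate}
\item $\pi(P)$ is as close as we wish to $t_v$, for all non-complex $v\in T$;
\item $\delta(P)=\delta(P_v)$ in $H^1(k_v,M)$, for all $v\in T$;
\item $\inv_v\,\gamma(P)=0$, for all $v\notin T$.
\end{enumerate}
\end{theorem}

We first note what parts 1 and 2 give. If $t=\pi(P)$ is close to $t_v$, the implicit function theorem provides $P_v'\in E_t(k_v)$ close to $P_v$. Since $\delta$ is locally constant,
\begin{equation}\label{near}
P\in P_v'+2E_t(k_v).
\end{equation}
By (\ref{doubles}) and (\ref{near}), we are therefore free to add to the family new places $v$ with $\gamma(P_v)=0$, as long as (A1) is preserved. Adding places with $y_v=(o,1)$, we may assume that $\Pic(\cO_T)=0$. Then $\cO_T^*/2$ is the group of classes in $k^*/2$ with even valuation outside $T$, and it contains $\Delta_0$.

\begin{lemma}\label{xi}
After adding two places to the family, there is $\xi\in\cO_T^*/2\otimes M$ with $\xi=\delta(P_v)$ in $H^1(k_v,M)$ for all $v\in T$.
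\end{lemma}

\begin{proof}
Let $a_v\in k_v^*/2$, for $v\in T$, satisfy $\sum_{v\in T}(a_v,u)=0$ for all $u\in\Delta_0$. We claim that there are a prime $q\notin T$, split completely in $N$, and an element $a\in\cO^*_{T\cup\{q\}}$ of odd valuation at $q$, with $a=a_v$ in $k_v^*/2$ for all $v\in T$.

Let $k_T$ be the field generated by the square roots of the $T$-units. The character $u\mapsto\sum_{v\in T}(a_v,u)$ of $\cO_T^*/2$ is an element of $\mathrm{Gal}(k_T/k)$. It is trivial on $k_T\cap N=k(\sqrt{\Delta_0})$, so it is the Frobenius of some $q\notin T$ split completely in $N$. Consider the id\`ele with components $a_v$ at $T$, a uniformiser at $q$, and $1$ elsewhere. It is killed by every quadratic character unramified outside $T$. By class field theory it is the product of an element of $k^*$, a square, and an element of $\prod_{v\notin T}\cO_v^*$. Since $\Pic(\cO_T)=0$, the claim follows.

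By (A1) the claim applies to $a_v=\delta_1(P_v)$. It gives an element $\xi_1$ and a prime $q_2$. Apply it again to $T\cup\{q_2\}$, with $a_v=\delta_2(P_v)$ for $v\in T$ and $a_{q_2}=1$. This gives $\xi_2$ and a prime $q_1$. By (A1) and reciprocity for $(\xi_1,\xi_2)$, the element $\xi_1$ is a square at $q_1$. Thus $\xi=(\xi_1,\xi_2,\xi_1\xi_2)$ lies in $k_{q_j}^*/2\otimes R_j$ for $j=1,2$.

At $q_j$ choose a special point of type $j$, a point $P_{q_j}$ above it with $\delta(P_{q_j})=\xi$, and $\mu_{q_j}=1$. Then $\gamma(P_{q_j})=0$. The values of $\mathcal F$ at $y_{q_j}$ form a group of order $2$, and $-1$ is a square at $q_j$. So all symbols vanish there, and (A1) persists.
\end{proof}

Fix such a $\xi$, and let $\Delta\subset\cO_T^*/2$ be generated by $\Delta_0,\xi_1,\xi_2$. For each non-complex $v\in T$ fix a neighbourhood $\Omega_v$ of $(t_v\mu_v,\mu_v)$, which is a cone if $v$ is real. We take it so small that $t=\lambda/\mu$ is as close to $t_v$ as required, and that $W(t)$ and the classes of the $l_i$ in $k_v^*/2$ are constant on it.

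A \emph{solution} of the family is a pair $\mathbf x=(\lambda,\mu)\in\cO_T^2$, lying in every $\Omega_v$, such that the ideals $\fp_i=l_i(\mathbf x)\cO_T$, for $0\leq i\leq n$, are distinct non-zero primes. Its \emph{sign} is
\[
\epsilon(\mathbf x)=[l_1(\mathbf x)/\fp_0].
\]
The sign is not determined by the family, so we have to control it separately.

\begin{lemma}\label{sign}
There are solutions of both signs.
\end{lemma}

\begin{proof}
Choose a prime $\mathfrak r\notin T$, and $c\in k^*$ close to $1$ at $T$ with valuation $1$ at $\mathfrak r$. Let $T'$ be the union of $T$ and the primes at which $c$ is not a unit. Apply theorem \ref{kai} to $T'$ and the $2n+1$ forms
\[
\mu,\qquad\mu-\lambda/e_i,\qquad\mu-c\lambda/e_i .
\]
At $v\in T$ we ask that both $\mathbf x=(\lambda,\mu)$ and $\mathbf x'=(c\lambda,\mu)$ lie in $\Omega_v$. At $v\in T'\setminus T$ we ask that $\lambda$ and $c\lambda$ have positive valuation, and that $\mu$ be a unit which is a non-square exactly when $v=\mathfrak r$. Then $\mathbf x$ and $\mathbf x'$ are solutions with the same $\fp_0$. Since $l_1(\mathbf x')\equiv c\,l_1(\mathbf x)$ modulo $\fp_0$, reciprocity gives
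\[
\epsilon(\mathbf x')-\epsilon(\mathbf x)=[c/\fp_0]=\sum_{v\in T'}(c,\mu)_v=\tfrac12 .\qedhere
\]
\end{proof}

Let $\Gamma_T=\cO_T^*/2\times\langle l_0,\dots,l_n\rangle$, where the $l_i$ are independent elements of order $2$. Let $\mathbf x$ be a solution and $t=\lambda/\mu$. Evaluation at $\mathbf x$ identifies $\Gamma_T$ with the group of classes in $k^*/2$ of even valuation outside $T\cup\{\fp_0,\dots,\fp_n\}$. The curve $E_t$ has good reduction outside this set. Hence evaluation maps the group
\[
\cS(\mathbf x)=\{b\in\Gamma_T\otimes M:\ b(\mathbf x)\in\Sel(E_t)\}
\]
isomorphically onto $\Sel(E_t)$.

\begin{lemma}\label{final}
The elements of $\Delta$ are squares at every $\fp_i$. For $b\in\Gamma_T\otimes M$, whether $b(\mathbf x)$ lies in $W(t)$ at $\fp_i$ depends only on $b$, on $\epsilon(\mathbf x)$, and on the character
\begin{equation}\label{frob}
u\mapsto\sum_{v\in T}(u,l_i(y_v))
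\end{equation}
evaluated on the constant factors of the coordinates of $b$.
\end{lemma}

\begin{proof}
By reciprocity, (\ref{frob}) equals $[u/\fp_i]$ for $u\in\cO_T^*/2$. It vanishes on $\Delta$ by (A1).

Take the uniformisers $\varpi_i=\tau_i(t)$ at $\fp_i$ for $i\geq1$, and $\varpi_0=\tau_1(t)^{-1}$ at $\fp_0$. At $\fp_0$ we have $\tau_l(t)\varpi_0\equiv e_1/e_l$, which is a square. Also $\mu=\varpi_0\,l_1(\mathbf x)$, and $[l_1(\mathbf x)/\fp_0]=\epsilon(\mathbf x)$. At $\fp_i$ with $i\geq1$ we have $\tau_l(t)\equiv1-e_i/e_l$ for $l\neq i$, which is a square. Reciprocity for $(l_0(\mathbf x),l_i(\mathbf x))$ and (A1) give
\[
[\mu/\fp_i]=[l_i(\mathbf x)/\fp_0]=\epsilon(\mathbf x).
\]
So the stated data determine the coordinates of $b(\mathbf x)$ in the basis of $k_{\fp_i}^*/2$ formed by $\varpi_i$ and a non-square unit. Moreover each $(c_j-c_l)(t)$ is a square unit times a power of $\varpi_i$ whose exponent is independent of $\mathbf x$. By lemma \ref{local}, the description of $W(t)$ in this basis is independent of $\mathbf x$.
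\end{proof}

In particular $\xi$ is trivial at each $\fp_i$, and therefore $\xi\in\cS(\mathbf x)$.

\begin{lemma}\label{lower}
Suppose that some $b\in\cS(\mathbf x)$ has a coordinate $b_j$ outside $\Delta\times\langle\tau_1,\dots,\tau_n\rangle$. Then we can add a place $q$ to the family, with $\gamma(P_q)=0$ and $\delta(P_q)=\xi$, so that the new family is admissible and has a solution $\mathbf x'$ with $|\cS(\mathbf x')|<|\cS(\mathbf x)|$.
\end{lemma}

\begin{proof}
Write $b_j$ as $u\mu^d$ times a monomial in the $\tau_i$, where $u\in\cO_T^*/2$ and $d\in\{0,1\}$. Choose $q\notin T$ split completely in $N(\sqrt{\xi_1},\sqrt{\xi_2})$, and a unit $\mu_q\in k_q^*$, such that $u\mu_q^d$ is not a square at $q$. This is clear if $d=1$. If $d=0$ then $u\notin\Delta$, so $u$ is not a square in that field, and Chebotarev's theorem applies.

Let $t_q$ be special of type $j$, and let $P_q$ be the origin of its fibre. Then $\gamma(P_q)=0$, and both $\delta(P_q)$ and $\xi$ are trivial at $q$. All the $l_i(y_q)$ have even valuation. So $q$ contributes nothing to (A1), nor to (\ref{frob}) for $u\in\cO_T^*/2$.

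By lemma \ref{sign}, the new family has a solution $\mathbf x'$ with $\epsilon(\mathbf x')=\epsilon(\mathbf x)$. Let $t'\in U(k)$ be the corresponding point. By lemma \ref{final}, an element $a\in\Gamma_T\otimes M$ belongs to $\cS(\mathbf x)$ if and only if $a(\mathbf x')$ satisfies the Selmer conditions for $E_{t'}$ at all places other than $q$. This applies to $b$. At $q$ the class $b(\mathbf x')$ is unramified and its $j$-th coordinate is not a square. Thus $b\notin\cS(\mathbf x')$.

Now let $a\in\cS(\mathbf x')$. At $q$ we have $a(\mathbf x')=s\otimes R_j$ for some $s$. The local pairings $\langle a(\mathbf x'),b(\mathbf x')\rangle$ vanish away from $q$, and hence also at $q$ by reciprocity. By (\ref{pairing}), $s$ has even valuation. Therefore $a\in\Gamma_T\otimes M$, and so $a\in\cS(\mathbf x)$. We have shown that $\cS(\mathbf x')$ is a proper subgroup of $\cS(\mathbf x)$.
\end{proof}

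\begin{proof}[Proof of theorem \ref{point}]
After finitely many applications of lemma \ref{lower}, we reach a solution $\mathbf x$ for which every $b\in\cS(\mathbf x)$ has all its coordinates in $\Delta\times\langle\tau_1,\dots,\tau_n\rangle$. In additive notation this means that
\[
b=b_0+\phi(\xi),\qquad b_0\in\mathcal H,\quad\phi\in\mathrm{End}(M).
\]
At the place that (A2) provides for $j$, the class $b_0(t)$ is trivial, $\xi=s\otimes R_j$ with $s$ not a square, and $W(t)=k_v^*/2\otimes R_j$. Hence $\phi(R_j)\in\{0,R_j\}$ for $j=1,2,3$. This forces $\phi$ to be zero or the identity. Then $b_0(t)\in\Sel(E_t)$, and (A3) gives $b_0\in\delta(\cE(U))$.

It follows that $\Sha(E_t)[2]$ is generated by the image of $\xi$. Its dimension is even, so it is zero. Thus $\xi=\delta(P)$ for some $P\in E_t(k)$, and parts 1 and 2 hold.

It remains to check part 3. The places that we added were dealt with after (\ref{near}). At $\fp_i$ the class $\delta(P)=\xi$ is trivial, so $\gamma(P)=0$ by (\ref{doubles}). At any other place $v\notin T$, the point $P$ is an $\cO_v$-point of the model of $\cE$, and $\gamma(P)\in\Br(\cO_v)=0$.
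\end{proof}

\section{Reciprocity laws for zero-cycles}

By a \emph{reciprocity law} we mean a family $\chi=(\chi_v)$ of homomorphisms $A_0(X_v)\to\Q/\Z$, all of $2$-power order and almost all zero, such that
\[
\sum_v\chi_v(z)=0\qquad\text{for all }z\in A_0(X).
\]
We prove theorem \ref{main} in the following dual form.

\begin{theorem}\label{laws}
Under the hypotheses of theorem \ref{main}, for every reciprocity law $\chi$ there is $\alpha\in\Br(X)\{2\}$ such that $\chi_v(z)=\inv_v\,\alpha(z)$ for all $v$ and all $z\in A_0(X_v)$.
\end{theorem}

Theorem \ref{main} follows at once. Indeed, suppose that $(z_v)_{v\in\Sigma}$ is not in the image of $A_0(X)$ in $\bigoplus_{v\in\Sigma}A_0(X_v)/2^m$. Then some character of this direct sum kills the image but not $(z_v)$. Extended by zero outside $\Sigma$, it is a reciprocity law. So $(z_v)$ is not orthogonal to $\Br(X)\{2\}$.

\begin{proof}[Proof of theorem \ref{laws}]
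A \emph{local point} will mean a point with values in a finite extension $K$ of some $k_v$, the field $K$ being part of the data. For a local point $P\in X(K)$ put
\[
\chi(P)=\chi_v\big(N_{K/k_v}([P]-[o])\big).
\]
This function is locally constant by lemma \ref{cont}. It vanishes on the zero section, which is a projective line through $o$. By Abel's theorem it is therefore a character on each $E_t(K)$.

We argue by induction on the order of $\chi$, the case $\chi=0$ being trivial. We may assume that $2\chi$ is given by $\beta\in\Br(X)\{2\}$, with $\beta(o)=0$. Then $\beta\in\Br'(\cE)$, and lemma \ref{half} gives $\gamma\in\Br'(\cE)$ with $2\gamma=\beta$. The function
\[
\theta=\chi-\gamma
\]
on local points of $\cE$ is locally constant. On each $E_t(K)$ it is a character that vanishes on $2E_t(K)$.

Attach to $\gamma$ the objects $N,\Delta_0,\mathcal H,\Sigma_0,V,\mathcal F$ of section 4. We enlarge $\Sigma_0$ so that $\chi_v=0$ outside it. Let $\mathcal G\subset\Br(V)$ be generated by $\gamma$ and the symbols $(f,g)$ with $f\in\mathcal F$ and $g\in\{l_0,\dots,l_n,\delta_1,\delta_2\}$. It is a finite $2$-group whose elements vanish at $(o,1)$. We regard $\chi$ and the elements of $\mathcal G$ as functions on the local points of $V$.

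\medskip\noindent{\bf Claim.} The function $\chi$ coincides with some $\alpha\in\mathcal G$.

\medskip
Grant the claim. Then $\alpha$ vanishes on $V(k_v)$ for almost all $v$, so theorem \ref{harari} gives $\alpha\in\Br(X\times\PP^1)=\Br(X)$. By the moving lemma, $A_0(X_v)$ is generated by cycles supported on $\cE$. So $\alpha$ has the required property.

Suppose that the claim is false. Choose $m$ such that $2^m$ kills $\chi$ and $\mathcal G$. Since $\mathcal G$ is finite, some integral combination of local points is killed by $\mathcal G$ but not by $\chi$. We make its coefficients positive by adding multiples of $2^m$. This gives a list of local points $y_1,\dots,y_s$, with repetitions allowed, such that
\begin{equation}\label{list}
\sum_ig(y_i)=0\quad\text{for all }g\in\mathcal G,\qquad\sum_i\chi(y_i)\neq0 .
\end{equation}
Appending $2^m$ copies of any local point preserves (\ref{list}). We use this to append two kinds of points.

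First, for each $j$ we append a point with non-trivial $\delta$ above a special point of type $j$, at an odd place split completely in $N$.

Secondly, let $b\in\mathcal H$ lie outside $\delta(\cE(U))$. Its image in $H^1(U,\cE)=\Br'(\cE)$ has order $2$. If this class vanished at all local points, it would lie in $\Br(X)$ by theorem \ref{harari}, contradicting (N). So there is a local point $t$ of $U$ with $b(t)\notin W(t)$. For each such $b$ we append a point of $V$ above $t$.

Let $y_i\in V(K_i)$, where $K_i$ is finite over $k_{v_i}$. By Krasner's lemma and weak approximation on monic polynomials of large degree, there is a finite extension $L/k$ with distinct places $w_i\mid v_i$ such that $L_{w_i}\cong K_i$ over $k_{v_i}$. We also require the defining polynomial to be irreducible over one further completion of $k$ that contains $N$. Then $L$ is linearly disjoint from $N$. So section 4 applies over $L$, with $NL$ in place of $N$ and with the same groups $\Delta_0,\mathcal H,\mathcal F$.

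Let $T$ consist of the $w_i$ and the places of $L$ above $\Sigma_0$. Put $y_{w_i}=y_i$, and $y_w=(o,1)$ for the other $w\in T$. This family is admissible. Indeed (A2) and (A3) hold because of the appended points. Condition (A1) holds by reciprocity when $f,g\in\Delta_0$, and by (\ref{list}) for the remaining pairs of generators.

Let $P\in\cE(L)$ be given by theorem \ref{point}, and write $P^{(w)}$ for $P$ viewed over $L_w$. By (\ref{near}) we have $\theta(P^{(w)})=\theta(y_w)$ for $w\in T$; at complex places both sides vanish. By part 3 of theorem \ref{point} and reciprocity, $\sum_{w\in T}\gamma(P^{(w)})=0$. By (\ref{list}), also $\sum_{w\in T}\gamma(y_w)=0$. Hence the cycle $z=N_{L/k}([P]-[o])\in A_0(X)$ satisfies
\[
\sum_v\chi_v(z)=\sum_{w\in T}\chi(P^{(w)})=\sum_{w\in T}\theta(P^{(w)})
=\sum_{w\in T}\theta(y_w)=\sum_i\chi(y_i)\neq0 .
\]
This is impossible, because $\chi$ is a reciprocity law. The claim is proved.
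\end{proof}

\section{Diagonal quartic surfaces}

In this section we deduce theorem \ref{quartic}. We need a suitable fibration, and we need condition (N). Consider the elliptic curves
\[
E:y^2=x^3-x,\qquad E':y^2=x(x^2-6x+1).
\]
They have $j$-invariants $12^3$ and $66^3$, and complex multiplication by $\Z[i]$ and $\Z[2i]$. Over an algebraically closed field, every smooth diagonal quartic surface is isomorphic to the Kummer surface of $E\times E'$. Indeed both are singular $K3$ surfaces with transcendental lattice $\mathrm{diag}(8,8)$, see \cite{SI} and \cite[Appendix]{ISZ}. The geometric Picard group is generated by the $48$ lines.

The fibration used in \cite{I} has no section, so we use another one.

\begin{lemma}\label{fibration}
Let $X/k$ be a smooth diagonal quartic surface whose lines are defined over $k$. Then $X$ has an elliptic fibration with a section, with non-constant $j$-invariant, with rational $2$-torsion, and with all singular fibres over $k$-points.
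\end{lemma}

\begin{proof}
Over $\ov k$ the surface is birational to
\[
y^2=x_1(x_1-1)(x_1-a)\,x_2(x_2-1)(x_2-b)
\]
for some $a,b\notin\{0,1\}$. The generic fibre of $t=x_1/x_2$ is
\[
y^2=t(tx-1)(tx-a)(x-1)(x-b).
\]
The four roots are rational, and their cross-ratio $\frac{(t-1)(bt-a)}{(t-a)(bt-1)}$ is non-constant. So this is an elliptic curve over $\ov k(t)$ with rational $2$-torsion and non-constant $j$-invariant.

The Galois group acts trivially on $\Pic(\ov X)$, and $X(k)\neq\emptyset$. Hence the pencil is defined over $k$. A $(-2)$-curve is the only effective divisor in its class, so every $(-2)$-curve is defined over $k$. This applies to the sections and to the components of reducible fibres. Finally, since the $2$-torsion is rational, every singular fibre is reducible.
\end{proof}

The next proposition shows that, for zero-cycles, the non-constancy found in \cite[\S6]{I} holds for every transcendental class of $2$-power order over every $2$-adic field.

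\begin{proposition}\label{wild}
Let $K$ be a finite extension of $\Q_2$ and $X/K$ a smooth diagonal quartic surface. Let $\alpha\in\Br(X)\{2\}$ have non-zero image in $\Br(\ov X)$. Then $\alpha$ does not vanish on $A_0(X)$.
\end{proposition}

\begin{proof}
Replacing $\alpha$ by a multiple, we may assume that its image has order $2$. Corestriction preserves local invariants, so we may enlarge $K$ freely. It suffices to find two $K$-points at which $\alpha$ takes different values.

Let $A=E\times E'$. By \cite[Propositions 1.3 and 3.3]{SZ2}, pull-back identifies $\Br(\ov X)$ with $\Br(\ov A)$, and $\Br(\ov A)[2]$ is the quotient of
\[
E[2]\otimes E'[2]=\mathrm{Hom}(E[2],E'[2])
\]
by the image of $\mathrm{Hom}(\ov E,\ov{E'})$. The tensor $R\otimes R'$ corresponds to the symbol $(\delta_R,\delta_{R'})$, where $\delta_R$ is the coordinate $x-x(R)$ of the Kummer map.

The $2$-isogenies $E\to E'$ with kernels generated by $(1,0)$ and $(-1,0)$ both map $E[2]$ onto the subgroup generated by $(0,0)$. So they span $E[2]\otimes(0,0)$. After enlarging $K$, the pull-back of $\alpha$ is therefore $(\delta_R,\delta_{R'})$, with $R'=(3+2\sqrt2,0)$ and some non-zero $R\in E[2]$. This class vanishes at the origin. We must show that $\delta_R(E(K))$ and $\delta_{R'}(E'(K))$ are not orthogonal for the Hilbert symbol.

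Let $v$ be the normalised valuation of $K$, let $\fm$ be the maximal ideal, and put $\kappa=v(2)$. Both $j$-invariants lie in $\fm$, so we may assume that both curves have good supersingular reduction. For either curve take a minimal equation
\[
y_1^2+a_1x_1y_1+a_3y_1=x_1^3+\cdots,\qquad x=u^2x_1+r .
\]
Then $a_1\in\fm$ and $a_3$ is a unit, so $2y_1+a_1x_1+a_3$ is a unit at integral points. We may assume that there is an integral $K$-point $Q$. A point $R$ of order $2$ reduces to the origin, so $\nu(R)=-v(x_1(R))$ is positive. Evaluating the identity
\[
4\prod_R(x_1-x_1(R))=(2y_1+a_1x_1+a_3)^2
\]
at $Q$ gives $\sum_R\nu(R)=2\kappa$. Hence if two points of order $2$ have $x_1$-coordinates with integral difference, then both have $\nu<\kappa$. By Hensel's lemma, $x_1$ takes every value in $x_1(Q)+\fm$ on $K$-points. As $\delta_R$ is a homomorphism, its image contains the classes of $1+\fm^{\nu(R)+1}$.

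The equation of $E$ has discriminant $2^6$, so $v(u^2)=\kappa$. The $x_1$-coordinates of $(\pm1,0)$ then differ by a unit, so these points have $\nu<\kappa$. The $x_1$-coordinates of $(0,0)$ and $(1,0)$ differ by $u^{-2}$, so $\nu((0,0))=\kappa$. In all cases $\nu(R)\leq\kappa$.

The equation of $E'$ has discriminant $2^9$, so $v(u^2)=3\kappa/2$. The difference of the roots $3\pm2\sqrt2$ has valuation $5\kappa/2$. Therefore $\nu(R')<\kappa$.

After a further ramified extension we have $\nu(R)+\nu(R')\leq2\kappa-4$. Choose an odd $a>\nu(R)$ with $2\kappa-a>\nu(R')$. Choose $s,s'\in K$ with $v(s)=a$ and $v(s')=2\kappa-a$, such that $K(\sqrt{1-ss'})$ is the unramified quadratic extension of $K$. Apply the Steinberg relation to
\[
\frac{1-s}{1-ss'}+\frac{s(1-s')}{1-ss'}=1 .
\]
Since $1-ss'$ is orthogonal to all units, we get $(1-s,1-s')=(1-ss',s)=\frac12$. But $1-s\in\delta_R(E(K))$ and $1-s'\in\delta_{R'}(E'(K))$. This finishes the proof.
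\end{proof}

\begin{proof}[Proof of theorem \ref{quartic}]
The group $\Pic(\ov X)$ is torsion-free with trivial Galois action, so $H^1(k,\Pic(\ov X))=0$. Hence every non-constant class in $\Br(X)$ is transcendental. Proposition \ref{wild}, applied at any place above $2$, gives condition (N). We conclude by lemma \ref{fibration} and theorem \ref{main}. The lines of $S$ are defined over $\Q(i,\sqrt2)$.
\end{proof}

For $X$ as in theorem \ref{quartic}, put $B=(\Br(X)/\Br(k))\{2\}$. This group is finite by \cite{SZ1}. Its exponent is unbounded as $k$ grows, because $\Br(\ov X)\cong(\Q/\Z)^2$.

\begin{corollary}\label{cor}
Keep the hypotheses of theorem \ref{quartic}. Let $v_1,\dots,v_r$ be the places of $k$ above $2$, and let $\phi_1,\dots,\phi_r$ be characters of $B$ whose sum is zero. Then there is $z\in A_0(X)$ with
\[
\inv_{v_j}\,\alpha(z)=\phi_j(\alpha)\qquad\text{for all }\alpha\in B\text{ and all }j.
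\]
In particular $A_0(X)$ has a quotient isomorphic to $B^{\,r-1}$.
\end{corollary}

\begin{proof}
By proposition \ref{wild}, each $A_0(X_{v_j})$ maps onto the dual of $B$. Choose $z_{v_j}$ mapping to $\phi_j$, and put $z_v=0$ at the other places. This family is orthogonal to $\Br(X)\{2\}$. Apply (E$_2$) with $m$ such that $2^m$ kills $B$.
\end{proof}

\noindent{\bf Remark.} All $k$-points on the $48$ lines are rationally equivalent. So when some $\phi_j$ is non-zero, the cycle $z$ cannot be supported on the lines. Its existence comes from the parity of $\dim\Sha[2]$ in the proof of theorem \ref{point}, which is the only place where we use the finiteness of $\Sha$.

\end{document}
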